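\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\R{\mathbb R}
\def\E{\mathcal E}
\def\Res{\mathcal R}
\def\Lc{\mathcal L}
\def\Dt{\mathcal D}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fd{\mathfrak d}
\def\fk{\mathfrak k}
\def\fx{\mathfrak x}
\def\fy{\mathfrak y}
\def\bl{\mathbf l}
\def\br{\mathbf r}
\def\bw{\mathbf w}
\def\bn{\mathbf n}
\def\ve{\varepsilon}
\def\la{\lambda}
\def\pa{\partial}
\newcommand{\av}[1]{[\![#1]\!]}

\begin{document}
\title{\bf Optimal convergence rates toward generic Riemann solutions for the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Wang and Yu proved that the superposition of a weak rarefaction wave, a viscous contact wave and a shifted shock profile attracts nearby solutions of the one-dimensional hard-sphere Boltzmann equation. Their theorem gives no rate, and of the shift it says only that it is $o(t)$. We determine both when the initial perturbation has a finite spatial moment, which need not be small. The distance to their composite wave is asymptotic to an explicit positive multiple of $t^{-1/2}\log t$. If the contact wave is also displaced, by an explicit multiple of $\log t$, the distance is exactly of order $t^{-1/2}$, and no choice of shifts does better. The shift of the shock is $\fx\log t+X_\infty+o(1)$ with an explicit $\fx>0$.
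\end{abstract}
\tableofcontents

\section{Introduction}

Planar flows of a gas of hard spheres are governed by
\begin{equation}\label{B}
f_t+\xi_1f_x=Q(f,f),\qquad
Q(g,h)=\int_{\R^3}\!\int_{\mathbb S^2_+}|(\xi-\xi_*)\cdot\Omega|\big(g(\xi')h(\xi_*')-g(\xi)h(\xi_*)\big)\,d\Omega\,d\xi_*,
\end{equation}
where $\xi',\xi_*'$ are the velocities after an elastic collision. When $f$ has different Maxwellian limits at $x=\pm\infty$, its large-time behavior is described by the Riemann problem for the Euler equations.

Single waves are well understood. Weak shock profiles were constructed in \cite{CN}. Their positivity and stability were proved in \cite{LY04}, and pointwise estimates for their perturbations in \cite{Yu}. Rarefaction waves were treated in \cite{LYYZ}, and contact waves, with a rate, in \cite{HXY}. For the generic pattern, which contains all three waves, stability was proved by Kang, Vasseur and Wang \cite{KVW} for the Navier--Stokes--Fourier system and by Wang and Yu \cite{WY} for \eqref{B}. Both papers use the $a$-contraction method \cite{KV}. They obtain uniform convergence, without a rate, after the shock is shifted by a function whose derivative tends to zero. Choe, Kang and Kim \cite{CKK} have since justified the hydrodynamic limit toward such patterns. For the Navier--Stokes--Fourier system with small $H^2$ perturbations, Chen \cite{Chen} has obtained the uniform rate $t^{-1/12}$, and the rate $t^{-1/4}$ in time average. We know of no earlier rate for the generic pattern of \eqref{B}.

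In this paper we find the exact rate for spatially localized perturbations (Theorem \ref{main}). The reason for the logarithms is the following. A rarefaction fan produces entropy and emits sound at a rate proportional to $1/t$. The entropy collects at the contact wave, the sound is absorbed by the shock, and both waves are displaced by multiples of $\log t$. That a viscous rarefaction wave creates waves of mass $O(\log t)$ in the other families was found by Szepessy and Zumbrun \cite{SZ}.

The anti-derivative of the perturbation is of size $\log t$ on an interval of length $t$, so the classical anti-derivative energy method does not apply. Moreover an $L^2$ bound is too weak for the quadratic terms to be treated as perturbations. We therefore estimate the acoustic anti-derivatives by the maximum principle. The two acoustic families are the extreme ones, so the anti-derivative of the relative entropy is monotone along their characteristics, up to terms that the maximum principle tolerates. It absorbs all transversal quadratic interactions. The resulting bound is superlinear in the $L^2$ norm of the perturbation, and this forces the energy to decay. Among known tools we use the macro-micro decomposition \cite{LY04,LYY}, the weight and Poincar\'e inequality of \cite{KV,KVW}, Kawashima's compensating terms \cite{Kaw}, transversal weights in the spirit of Goodman \cite{Go} and Alinhac \cite{Al}, and the Hopf--Cole transformation.

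From now on $x$ is the Lagrangian mass coordinate and the gas constant is $\frac23$. Let $U=(v,u,E)\in\R^5$ consist of the specific volume, velocity and total energy of $f$, and let
\[
\theta=E-\tfrac12|u|^2,\qquad p=\frac{2\theta}{3v},\qquad s=\log\theta+\tfrac23\log v,\qquad c^2=\frac{5p}{3v}.
\]
Equation \eqref{B} becomes
\begin{equation}\label{LB}
f_t+T_Uf_x=Q(f,f),\qquad T_U=(\xi_1-u_1)/v .
\end{equation}
Write $f=M(U)+G$, where $M(U)$ is the local Maxwellian. Then $G$ is microscopic, that is, its five conserved moments vanish. Let $P_U$ be the projection onto microscopic functions along the range of $M'(U)$, let $L_U$ be the collision operator linearized at $M(U)$, and let $\Gamma_U=P_UT_UM'(U)$. Then
\begin{equation}\label{mm}
U_t+(F(U)+\Pi G)_x=0,\qquad G_t+P_UT_UG_x+\Gamma_UU_x=L_UG+Q(G,G),
\end{equation}
with $F=(-u_1,p,0,0,pu_1)$ and $\Pi G=\int\xi_1(0,\xi,\frac12|\xi|^2)G\,d\xi$. The matrix $B=-\Pi L_U^{-1}\Gamma_U$ is the Navier--Stokes--Fourier viscosity matrix:
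\[
B(U)U_x=v^{-1}\big(0,\ \tau,\ \kappa\theta_x+u\cdot\tau\big),\qquad \tau=\mu\,(\tfrac43u_{1x},u_{2x},u_{3x}).
\]
For hard spheres $\mu$ and $\kappa$ are positive multiples of $\sqrt\theta$. We put $A=F'$ and $S=-\nabla^2s>0$. The matrices $SA$ and $SB$ are symmetric. The eigenvalues of $A$ are $0$ (triple) and $\pm c$, and $\bl_\pm=\nabla u_1\pm\nabla p/c$ are left eigenvectors for $\pm c$.

We assume that $U_-$ is joined to $U_*$ by a 1-rarefaction wave, $U_*$ to $U^*$ by a contact discontinuity, and $U^*$ to $U_+$ by a 3-shock of speed $\sigma$, with $u_2=u_3=0$ at the four states. The strengths
\[
\delta_R=v_*-v_-,\qquad \delta_C=|v^*-v_*|,\qquad \delta_S=v_+-v^*
\]
are positive. By Galilean invariance we take $u_*=u^*=0$. The fan occupies $\la_-\le x/t\le\la_*$, where $\la_-=-c(U_-)$ and $\la_*=-c_*$. The jump at the shock is $[U]=\delta_S(1,-\sigma,0,0,-p_+)$.

Section 2 describes the waves and states the result. Section 3 reduces it to two propositions. Section 4 treats the collision operator, and Sections 5 and 6 contain the energy estimates. The two propositions are proved in Sections 7 and 8. Two computations are left to the Appendix.

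\emph{Notations.} With the global Maxwellian $M_\#=M(U_\#)$ of Theorem \ref{WYthm}, put $\langle g,h\rangle=\frac23v_\#\int gh/M_\#\,d\xi$. Let $|g|$ be the associated norm, and let $|g|_\nu=|\nu^{1/2}g|$ and $|g|_*=|\nu^{-1/2}g|$, where $\nu=1+|\xi|$. The symbols $O_\nu$ and $O_*$ refer to these norms. By $\|\cdot\|$, $\|\cdot\|_\nu$, $\|\cdot\|_{H^k}$ and $\|\cdot\|_\infty$ we mean the corresponding $L^2$, Sobolev and supremum norms in $x$. Constants $C_0$ depend only on $U_+$. Other constants, including those in $\lesssim$ and $O(\cdot)$, may depend on the solution but not on $t$ or $x$; $c_0$ is a small positive one. Estimates are meant for $t\ge T_0$ with $T_0$ large. We write $t^{a+}$ for $t^a$ times a power of $\log t$, and
\[
\zeta=\frac xt,\qquad \Lambda_\la=\operatorname{sech}\frac{x-\la t}{\sqrt t},\qquad \Lambda=\Lambda_{\la_-}+\Lambda_{\la_*}+\Lambda_0,\qquad
\av{\phi}(t)=\int_{T_0}^t\Big(\frac\tau t\Big)^3\phi(\tau)\,d\tau .
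\]

\section{Preliminaries and main result}

\subsection{Approximate rarefaction wave}
Let $\mathbf U(\la)$, $\la_-\le\la\le\la_*$, be the point of the rarefaction curve with $c=-\la$. Put $\br_1=\mathbf U'$, and let $\bl_1$ be the multiple of $\bl_-$ with $\bl_1\cdot\br_1=1$. The inviscid wave is
\[
U^r=\mathbf U(I^r_x),\qquad I^r=\max_{\la_-\le\la\le\la_*}\big(\la x-\tfrac12\la^2t\big).
\]
Let $I$ be the convolution of $I^r$ in $x$ with $t^{-1/2}j(x/\sqrt t)$, where $j$ is a smooth even probability density supported in $[-1,1]$. Set $w=I_x$ and $U^R=\mathbf U(w)$. Outside the two \emph{edge layers} $|x-\la_-t|\le\sqrt t$ and $|x-\la_*t|\le\sqrt t$ we have $w=I^r_x$ and $I_t+\frac12w^2=0$. Inside them $I-\la x+\frac12\la^2t$ is a smooth function of $(x-\la t)/\sqrt t$. Hence, for $k\ge0$,
\begin{equation}\label{rar}
|U^R-U^r|\lesssim t^{-1/2},\qquad |\pa_x^kw_x|+|\pa_x^k(I_t+\tfrac12w^2)|\lesssim t^{-1-k/2}.
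\end{equation}

\subsection{Viscous contact wave}
Let $\Theta(t,x)$ be the function of $x/\sqrt t$ which joins $\theta_*$ to $\theta^*$ and solves
\begin{equation}\label{Theta}
\Theta_t=\Big(\frac{9p_*\kappa(\Theta)}{10\Theta}\Theta_x\Big)_x .
\end{equation}
Its derivative does not vanish, and $|\pa_x^k\Theta|\le C_0\delta_Ct^{-k/2}e^{-x^2/(C_0t)}$; see \cite{HXY}. Put
\[
\br_0=\Big(\frac2{3p_*},0,0,0,1\Big),\qquad U^C=\Theta\,\br_0+\Big(0,\frac{3\kappa(\Theta)\Theta_x}{5\Theta},0,0,0\Big).
\]
This is the contact wave of \cite{WY} up to $O(1/t)$. By \eqref{Theta},
\begin{equation}\label{con}
U^C_t+\big(F(U^C)-B(U^C)U^C_x\big)_x=\pa_x\,O(\Lambda_0/t),
\end{equation}
and each $x$-derivative of the $O$-term gains a factor $t^{-1/2}$.

\subsection{Boltzmann shock profile}
Let $F^S(y,\xi)=M(U^S)+G^S$ be the shock profile. Let $\br_3$ be the eigenvector of $A(U^*)$ for $c^*$ with first entry $1$, and let $\bl_3$ be the left eigenvector with $\bl_3\cdot\br_3=1$. We use the following facts from \cite[Lemma 2.3]{WY}, which is based on \cite{LY13}. The constants in this subsection are of type $C_0$.
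\begin{equation}\label{prof}
\begin{gathered}
0<v^S_y\le C_0\delta_S^2e^{-\delta_S|y|/C_0},\qquad |\pa_y^kU^S|+|\pa_y^{k-1}G^S|_\nu\le C_0\delta_S^{k-1}v^S_y\quad(1\le k\le4),\\
U^S_y=v^S_y\big(\br_3+O(\delta_S)\big),\qquad \Pi G^S=-B(U^S)U^S_y+O(\delta_Sv^S_y).
\end{gathered}
\end{equation}
Also $c^*-\sigma$ and $\sigma-c(U_+)$ are positive and comparable with $\delta_S$. The next lemma is proved in the Appendix.

\begin{lemma}\label{logistic}
Let $z=(v^S-v^*)/\delta_S$. At $U^*$ let $b_3=-\nabla c\cdot\br_3>0$ and $d_3=\bl_3\cdot B\br_3>0$. Then
$z_y=\frac{b_3\delta_S}{2d_3}\,z(1-z)\,(1+O(\delta_S))$.
\end{lemma}

\subsection{Main result}
For shifts $X(t)$ and $Y(t)$ define the composite wave
\[
f^{X,Y}=M(U^r(t,x))+M(U^C(t,x-Y))+F^S(x-\sigma t-X)-M(U_*)-M(U^*).
\]
We start from the following result. It combines Theorem 2.4 and Proposition 3.1 of \cite{WY} with the consequences drawn in Sections 3.4 and 3.7 there. The choice of $M_\#$ is made in Sections 5 and 6 there.

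\begin{theorem}[Wang--Yu]\label{WYthm}
Given $U_+$ and a small $\eta_0>0$, there are $\delta_0,\ve_0\in(0,\eta_0)$ and $U_\#$ with $|U_\#-U_+|\le\eta_0$ such that the following holds. Suppose that $f_0\ge0$ and
\begin{equation}\label{small}
\delta_R+\delta_C+\delta_S\le\delta_0,\qquad \sum_\pm\|f_0-M(U_\pm)\|_{L^2(\R_\pm)}+\|(f_{0x},f_{0t})\|_{H^1}\le\ve_0 .
\end{equation}
Then \eqref{LB} has a unique global solution $f\ge0$. There is a shift $X_0$ with $\dot X_0\to0$ and $\|f-f^{X_0,0}\|_\infty\to0$.

Let $V^0$ be the difference between $U$ and the smooth composite wave of \cite{WY}, and let $\widetilde G=G-G^S$, the shock being at $\sigma t+X_0$. Then $\sup_t\|(V^0,\widetilde G)\|_{H^2}\le\eta_0$,
\[
\int_0^\infty\Big(\dot X_0^2+\int v^S_y|V^0|^2dx+\|\nabla_{t,x}V^0\|_{H^1}^2+\|\nu^{1/2}\nabla_{t,x}\widetilde G\|_{H^1}^2\Big)dt<\infty,
\]
and $\|\widetilde G\|_\nu^2$ is bounded by $C/(1+t)$ plus an integrable function of $t$.
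\end{theorem}

With $\mu_*=\mu(\theta_*)$, $\kappa_*=\kappa(\theta_*)$ and $\Phi(r)=r-1-\log r$, define
\begin{equation}\label{const}
\begin{gathered}
\fx=\frac{3(10\mu_*+3\kappa_*)\,\Phi\big(\sqrt{\theta_*/\theta_-}\big)}{\delta_S\,\big[5\sigma+c_*(3+2p_+/p_*)\big]},\qquad
\fy=-\frac{3\mathfrak m}{10(\theta^*-\theta_*)},\\
\mathfrak m=\frac3{20}(10\mu_*+3\kappa_*)\,c_*v_*\log\frac{\theta_-}{\theta_*}+\sigma^2\delta_S^2\,\fx .
\end{gathered}
\end{equation}
Since $\theta_->\theta_*$, we have $\fx>0$, $\mathfrak m>0$ and $\fy\ne0$.

\begin{theorem}\label{main}
Let $\eta_0$ be small, depending only on $U_+$, and let $f$ be a solution given by Theorem \ref{WYthm}. Assume that for some $\alpha>\frac12$
\begin{equation}\label{mom}
\sum_\pm\big\|(1+|x|)^\alpha\big(f_0-M(U_\pm)\big)\big\|_{H^1(\R_\pm)}<\infty .
\end{equation}
Then there is a shift $X$, with $X-X_0\to0$, that has the following properties.
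\begin{itemize}
\item[(1)] There are $X_\infty\in\R$ and $\ve>0$ such that $X(t)=\fx\log t+X_\infty+O(t^{-\ve})$.
\item[(2)] If $\alpha>\frac34$ and $Y(t)=\fy\log t$, then for large $t$
\begin{equation}\label{rate}
c_0\,t^{-1/2}\le\|f(t)-f^{X,Y}(t)\|_\infty\le C\,t^{-1/2}.
\end{equation}
The lower bound holds for all shifts $X=o(t)$ and $Y$.
\item[(3)] If $\alpha>\frac34$, then
\[
\lim_{t\to\infty}\frac{\sqrt t}{\log t}\,\|f(t)-f^{X,0}(t)\|_\infty=|\fy|\max_x\big|\pa_xM\big(\Theta(1,x)\br_0\big)\big|>0 .
\]
\end{itemize}
\end{theorem}

\begin{remark}
The quantity in \eqref{mom} may be arbitrarily large, and no relation between $\ve_0,\delta_R,\delta_C,\delta_S$ is required. The constants \eqref{const} do not depend on the perturbation. By (1), Theorem \ref{WYthm} fails for these data with every bounded shift.
\end{remark}

\begin{remark}
Some localization is necessary: under \eqref{small} alone no rate $t^{-a}$ with $a>\frac14$ holds. Take Maxwellian data with $u_2(0,x)$ a small multiple of $(1+x^2)^{-b/2}$, where $\frac12<b<1$. The flux of $u_2$ is $O(|\widetilde G|)$, and $\int_0^t\|\widetilde G\|\lesssim\sqrt t$. So a smooth average of $u_2(t)$ over $[L,2L]$ is at least $c_0L^{-b}-CL^{-3/2}\sqrt t$. Choosing $L$ a large multiple of $t^{1/(3-2b)}$ gives $\|u_2(t)\|_\infty\gtrsim t^{-b/(3-2b)}$, and $b$ may be arbitrarily close to $\frac12$. We do not determine the best rate under \eqref{small} alone, nor whether (2) holds for $\frac12<\alpha\le\frac34$.
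\end{remark}

\section{Proof of main result}

We may assume $\alpha\le\frac78$.

\subsection{The ansatz and the shift}
Let $x_S=\sigma t+X(t)$, and evaluate the shock profile at $y=x-x_S$. Put
\begin{gather*}
U^a=U^R+U^C-U_*,\qquad G^a=L_{U^a}^{-1}\Gamma_{U^a}U^a_x,\\
\bar U=U^a+U^S-U^*,\qquad \bar G=G^a+G^S,\qquad \bar f=M(\bar U)+\bar G,\\
g=f-\bar f,\qquad V=U-\bar U,\qquad K=G-\bar G,\qquad J=F(U)-F(\bar U)+\Pi K .
\end{gather*}
A bar on $A$, $B$ or $S$ means evaluation at $\bar U$. By Theorem \ref{WYthm} and the implicit function theorem, for $t\ge T_0$ there is a unique $X$ near $X_0$ with
\begin{equation}\label{orth}
\int v^S_y\,\bl_3\cdot V\,dx=0 .
\end{equation}
The difference $X-X_0$ tends to zero and is square integrable in $t$. The smooth rarefaction and contact waves of \cite{WY} differ from ours by $O(t^{-1/4})$ in $L^2$, and their $x$-derivatives differ by $O(t^{-3/4})$ in $H^1$. Hence Theorem \ref{WYthm} gives
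\begin{equation}\label{known}
\begin{gathered}
|f-M_\#|+|f_x|\le C_0\eta_0,\qquad \|g\|_{H^2}\lesssim1,\qquad \|g\|_\infty\to0,\qquad \int_{T_0}^\infty\|V_x\|^2dt<\infty,\\
\|\nu^{1/2}g_x\|_{H^1}^2+\|K\|_\nu^2+\|\nu^{1/2}f_t\|^2_{H^1(\sigma t/2,\,3\sigma t/4)}\le\varpi(t),
\end{gathered}
\end{equation}
where $\varpi$ is $C/t$ plus an integrable function.

Since $X=o(t)$, the overlap of two different waves is exponentially small in $t$, with exponential decay in $x$. Such terms are omitted throughout. Subtraction gives
\begin{align}
&V_t+J_x=\dot XU^S_y-\Res,\label{eqV}\\
&K_t+P_UT_UK_x+\Gamma_UV_x-L_UK=(L_U-L_{\bar U})\bar G+Q(G,G)-Q(\bar G,\bar G)\notag\\
&\qquad\qquad-(\Gamma_U-\Gamma_{\bar U})\bar U_x-(P_UT_U-P_{\bar U}T_{\bar U})\bar G_x+\dot XG^S_y-\Res^1,\label{eqK}\\
&g_t+T_Ug_x-L_UK=(L_U-L_{\bar U})\bar G+Q(G,G)-Q(\bar G,\bar G)\notag\\
&\qquad\qquad-(T_U-T_{\bar U})\bar f_x+\dot XF^S_y-M'(\bar U)\Res-\Res^1 .\label{eqg}
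\end{align}
Here $\Res^1=G^a_t+P_{U^a}T_{U^a}G^a_x-Q(G^a,G^a)$ and, by \eqref{con},
\begin{equation}\label{res}
\Res=(w_t+ww_x)\br_1-(w_xB\br_1)_x+\pa_xO(\Lambda_0/t).
\end{equation}
Put $\fb=t^{-1/2}\Lambda_0+t^{-1}+v^S_y$. The bounds of Section 2 give, for $k\le2$,
\begin{equation}\label{bg}
\begin{gathered}
|\bar f_x|_\nu+|\bar G|_\nu\le C_0\fb,\qquad |\bar U_t|+|\bar u_x|+|\bar p_x|+|\bar f_{xx}|_\nu+|\bar f_{xxx}|_\nu\le C_0(t^{-1}+v^S_y),\\
|G^a_x|_\nu+|\Res^1|_*\lesssim\Lambda_0/t+t^{-3/2},\qquad
t^{1/2}\|\pa_x^k\Res\|+\|\nu^{-1/2}\pa_x^k\Res^1\|\lesssim t^{-3/4-k/2}.
\end{gathered}
\end{equation}

\subsection{Decay estimates}
\begin{proposition}\label{P1}
We have $\|g\|_{H^1}^2\lesssim t^{-1/2}\log^4t+t^{1-2\alpha}$, and part (1) of Theorem \ref{main} holds.
\end{proposition}
\begin{proposition}\label{P2}
If $\alpha>\frac34$ and $Y=\fy\log t$, then $\|K\|_\infty=o(t^{-1/2})$ and $\|V+Y\Theta_x\br_0\|_\infty\lesssim t^{-1/2}$.
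\end{proposition}

\subsection{Time-asymptotic behaviors}
Assume the two propositions. We have
\[
U^C(t,x-Y)=U^C(t,x)-Y\Theta_x\br_0+O(t^{-1}\log^2t),\qquad |G^a|+|U^R-U^r|\lesssim t^{-1/2}.
\]
At each point only one of the three waves is nonconstant, up to exponentially small terms. So Proposition \ref{P2} gives the upper bound in \eqref{rate}. Part (3) follows, because $f^{X,Y}-f^{X,0}=-Y\pa_xM(\Theta\br_0)+O(t^{-1}\log^2t)$.

For any $X=o(t)$ and any $Y$, the function $f^{X,Y}(t,0,\cdot)$ is exponentially close to a Maxwellian. The microscopic part of $f(t,0,\cdot)$ is $G^a+o(t^{-1/2})$. Its norm is at least $c_0t^{-1/2}$, since $\Pi G^a=-BU^a_x$ and $\Theta_x(1,0)\ne0$. The map $f\mapsto G$ is Lipschitz near $M_\#$, and the lower bound follows. This proves Theorem \ref{main}.

\section{Properties of the collision operator}

A subscript $\#$ means evaluation at $U_\#$. We recall from \cite{Grad,GPS} that $L_\#$ is symmetric, that it is a compact perturbation of multiplication by a function comparable with $-\nu$, and that, for microscopic $K$,
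\[
-\langle L_\#K,K\rangle\ge|K|_\nu^2/C_0,\qquad |Q(g,h)|_*\le C_0\big(|g|_\nu|h|+|g||h|_\nu\big).
\]
The Cauchy--Schwarz inequality in $(\xi_*,\Omega)$ and the pre-post collisional change of variables also give $|\nu^{-1}Q(g,h)|\le C_0|g||h|$; compare \cite{MZ}. By the Fredholm alternative at $U_\#$ and a Neumann series,
\begin{equation}\label{inv}
|L_U^{-1}h|_\nu\le C_0|h|_*,\qquad |L_U^{-1}h|\le C_0|\nu^{-1}h|
\end{equation}
for microscopic $h$ and $U$ near $U_\#$, with smooth dependence on $U$. With our normalization,
\[
|M'_\#V|^2=V\cdot S_\#V,\qquad \langle\Gamma_\#V,K\rangle=V\cdot S_\#\Pi K .
\]

The next lemma will be used four times, so $(V,K,h)$ denotes a general triple in it.

\begin{lemma}\label{kin}
Let $V\in\R^5$, a microscopic $K$, a function $h$ of $\xi$, and $\rho\ge0$ depend on $(t,x)$. Put $\fd=|V_x|^2+|K|_\nu^2+|K_x|_\nu^2$ and $\tilde\rho=\eta_0\fd^{1/2}+\rho$. Suppose that, with constants of type $C_0$,
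\begin{align*}
V_t+A_\#V_x&=O(|K_x|+\tilde\rho),& K_t+\Gamma_\#V_x-L_\#K&=O_*(|K_x|_\nu+\tilde\rho),\\
h_x-M'_\#V_x-K_x&=O_\nu(\tilde\rho),& h_{xt}+T_Uh_{xx}-L_\#K_x&=O_*(\tilde\rho).
\end{align*}
Then there are quadratic expressions $\fk$ and $\mathfrak j$, both $O\big((|V|+\fd^{1/2}+\rho)(\fd^{1/2}+\rho)\big)$, such that
\begin{equation}\label{kinineq}
\fk_t+\mathfrak j_x+V_x\cdot S_\#\Pi K+\tfrac23V_x\cdot S_\#B_\#V_x+\fd/C_0\le C_0\rho^2 .
\end{equation}
If $|V_x|\le C_0(|h_x|+\eta_0|V|)+\rho_0$, then $\frac14V\cdot S_\#V+\fk$ is comparable with $|V|^2+|K|^2+|h_x|^2$, up to an additive $O(\rho_0^2)$.
\end{lemma}

\begin{proof}
Write $[g,h]=-\langle L_\#g,h\rangle$ and $K_0=L_\#^{-1}\Gamma_\#V_x$, so that $[K_0,K_0]=V_x\cdot S_\#B_\#V_x$. Let $\equiv$ denote equality up to an $x$-derivative and $O((|K_x|_\nu+\tilde\rho)\fd^{1/2})$. Test the equation for $K$ with $K$ and with $K_0$. In the second computation use $\langle K,K_{0t}\rangle\equiv-\langle K_x,L_\#^{-1}\Gamma_\#V_t\rangle\equiv0$. This gives
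\[
\pa_t\big(\tfrac12|K|^2-\tfrac32\langle K,K_0\rangle\big)+V_x\cdot S_\#\Pi K+\tfrac14[K,K]+\tfrac34[K-K_0,K-K_0]+\tfrac34[K_0,K_0]\equiv0 .
\]
The form $S_\#B_\#$ controls the velocity and temperature components. For the volume component, let $V^v,V^u$ be the first two entries of $V$. Then
\[
-\pa_t(V^uV^v_x)\equiv V^v_x\,\nabla p_\#\cdot V_x+(V^u_x)^2\le-(V^v_x)^2/C_0+C_0[K_0,K_0].
\]
Finally test the last hypothesis with $h_x$. Since $L_\#M'_\#=0$ and $|\pa_xT_U|\le C_0\eta_0\nu$,
\[
\pa_t|h_x|^2+\pa_x\langle T_Uh_x,h_x\rangle+2[K_x,K_x]=O\big(\tilde\rho(\fd^{1/2}+\rho)\big).
\]
Take $\fk=\frac12|K|^2-\frac32\langle K,K_0\rangle-\ve_1V^uV^v_x+C_1|h_x|^2$. Choose $\ve_1$ small, then $C_1$ large to absorb $|K_x|_\nu\fd^{1/2}$, and then $\eta_0$ small. Both assertions follow from Young's inequality.
\end{proof}

\begin{lemma}\label{CE}
For the perturbation of Section 3, let $k_0=\Pi L_U^{-1}K$ and $k_1=\Pi L_U^{-1}P_UT_UK$. Then $k_0,k_1=O(|K|)$ and
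\begin{align*}
\Pi K={}&-\big(B(U)U_x-\bar B\bar U_x\big)+\pa_tk_0+\pa_xk_1\\
&+O\big((\fb+|g_x|+|K|)|K|+(t^{-1}+v^S_y)|V|+|\dot X|v^S_y+\Lambda_0/t+t^{-3/2}\big).
\end{align*}
\end{lemma}
\begin{proof}
By \eqref{mm}, $\Pi G=-B(U)U_x+\Pi L_U^{-1}(G_t+P_UT_UG_x-Q(G,G))$. The pair $(\bar U,\bar G)$ satisfies the same identity up to $O(|\Res^1|_*+|\dot X|v^S_y)$. Subtract, and take the derivatives of $K$ outside. The commutators are estimated by the second bound in \eqref{inv} and $|U_t|+|U_x|\lesssim\fb+|g_x|$.
\end{proof}

\section{Lower order estimates}

Fix smooth cutoffs which depend on $\zeta=x/t$ only. Let $\chi_S$ vanish for $\zeta\le\sigma/2$ and equal $1$ for $\zeta\ge3\sigma/4$. Let $\chi_0$ equal $1$ for $\zeta\le7\sigma/8$ and vanish for $\zeta\ge15\sigma/16$. With $\fd$ formed from the perturbation $(V,K)$, put
\[
D=\int(\fd+v^S_y|V|^2)\,dx,\qquad D_S=\int\chi_S^2(\fd+v^S_y|V|^2)\,dx .
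\]
Let $\mathcal I=[\la_-t+\sqrt t,\la_*t-\sqrt t]$ and $V^\perp=V-(\bl_1\cdot V)\br_1$, with $\bl_1,\br_1$ evaluated at $w$. Set
\[
\mathcal N=\int_{\R\setminus\mathcal I}|V|^2dx+\int_{\mathcal I}|V^\perp|^2dx .
\]
The energy identities below are justified, as usual, by mollification in $x$.

\begin{proposition}\label{low}
We have $|\dot X|\lesssim\min(D_S^{1/2},\|g\|_\infty)$. There are functionals $\E$ and $\E_S$, comparable with $\|g\|_{H^1}^2$ and $\|\chi_Sg\|^2+\|\chi_Sg_x\|^2$, such that
\begin{align}
\E'+c_0D+\frac3{4t}\E&\lesssim t^{-1}\mathcal N+t^{-3/2},\label{E0}\\
\E_S'+c_0D_S&\lesssim t^{-1}\Big(\int_{\sigma t/2}^\infty|V|^2dx+D\Big).\label{ES}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1. Relative entropy.} Let
\[
\eta=-s(U)+s(\bar U)+\nabla s(\bar U)\cdot V,\qquad q=\nabla s(\bar U)\cdot(F(U)-F(\bar U))=(p-\bar p)(u_1-\bar u_1)/\bar\theta,
\]
and $F(U|\bar U)=F(U)-F(\bar U)-\bar AV$. For a weight $a=1+O(\eta_0)$, equations \eqref{mm} and \eqref{eqV} give
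\begin{equation}\label{rel}
\begin{aligned}
(a\eta)_t+\big(aq+O(|V||K|)\big)_x={}&a_t\eta+a_xq-a\bar U_x\cdot\bar SF(U|\bar U)+aV\cdot\bar S(\dot XU^S_y-\Res)\\
&+V_x\cdot S_\#\Pi K+O\big(\eta_0\fd+(\fb+|a_x|)|V||K|+|\bar G_x||V|^2\big),
\end{aligned}
\end{equation}
with constants of type $C_0$. By \eqref{eqV}--\eqref{eqg}, Lemma \ref{kin} applies to $(V,K,g)$ with
\[
\rho=\fb|V|+|\dot X|v^S_y+|\Res|+|\Res_x|+|\Res^1|_*+|\Res^1_x|_* .
\]
We add \eqref{kinineq} to \eqref{rel}, and the terms $V_x\cdot S_\#\Pi K$ cancel. We take
\[
a=(\Theta/\theta_\#)(1+\delta_S^{1/2}z),\qquad \E=\int(a\eta+\fk)\,dx .
\]
Let $\mathcal H$ denote the sum of the first three terms on the right of \eqref{rel}.

\emph{Step 2. Contact and rarefaction.} We have $\nabla s=(p,-u,1)/\theta$. So at the contact wave
\[
\mathcal H=(a/\bar\theta)_x\,\bar\theta q+O\big((|a_t|+|\bar p_x|+|\bar u_x|)|V|^2\big)=O(\Lambda_0|V|^2/t).
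\]
In the fan, $\bar S\br_1=(\br_1\cdot\bar S\br_1)\bl_1$ and $\bl_1\cdot F''(\br_1,\br_1)=1$. Therefore
\[
\mathcal H=-w_xa\eta+O\big(w_x(|V^\perp||V|+|V|^3)\big),
\]
and $w_x=1/t$ on $\mathcal I$. These two waves thus contribute at most $-\frac78t^{-1}\int a\eta\,dx+C\mathcal N/t$.

\emph{Step 3. The shock.} Differentiate \eqref{orth} and use \eqref{eqV}:
\[
\dot X\int v^S_y\,\bl_3\cdot(U^S_y+V_x)\,dx=-\int v^S_{yy}\,\bl_3\cdot(J-\sigma V)\,dx .
\]
Since $\|V\|_\infty\to0$, near the shock $|\bl_3\cdot(J-\sigma V)|\le C_0(\delta_S|V|+|K|)$. The integral on the left is comparable with $\delta_S^3$. Hence $\delta_S\dot X^2\le C_0D_S$ and $|\dot X|\lesssim\|g\|_\infty$.

The covector $a\bar SU^S_y/v^S_y$ is a constant multiple of $\bl_3$ up to $O(\delta_S^{1/2})$. So \eqref{orth} gives
\[
\Big|\dot X\int aV\cdot\bar SU^S_y\,dx\Big|\le C_0\delta_S^{1/2}D_S .
\]
Write $V=\phi\,\br_3+V'$ with $\bl_3\cdot V'=0$, and let $s_3=\br_3\cdot S(U^*)\br_3$. Near the shock,
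\[
q-\sigma\eta\le-|V'|^2/C_0+C_0\delta_S|V|^2,\qquad a_x=(\theta^*/\theta_\#)\delta_S^{-1/2}v^S_y,\qquad a_t=-(\sigma+o(1))a_x .
\]
Together with $\bl_3\cdot F''(\br_3,\br_3)=-b_3$, this yields
\[
\mathcal H\le v^S_y\big(0.55\,b_3s_3\phi^2-\delta_S^{-1/2}|V'|^2/C_0\big).
\]
We now use the inequality $\int_0^1|\psi-\int_0^1\psi|^2dz\le\frac12\int_0^1z(1-z)|\psi_z|^2dz$ of \cite{KV}, with $\psi=(S_\#B_\#)^{1/2}V$. The mean of $\phi$ in $z$ is zero by \eqref{orth}, and $\br_3\cdot S_\#B_\#\br_3=d_3s_3+O(\eta_0)$. By Lemma \ref{logistic},
\[
\frac23\int V_x\cdot S_\#B_\#V_x\,dx\ge\int v^S_y\big(0.6\,b_3s_3\phi^2-C_0|V'|^2\big)dx .
\]
The last two inequalities leave a good term $C_0^{-1}\int v^S_y|V|^2dx$.

\emph{Step 4. Conclusion.} By \eqref{prof} and \eqref{bg}, the other terms of \eqref{rel}, together with $C_0\|\rho\|^2$, are at most
\[
C_0(\eta_0+\delta_S^{1/2})D+\frac{\E}{100\,t}+C\mathcal N/t+Ct^{-3/2}.
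\]
Also $t^{-1}\int|\fk|\,dx\le o(1)(D+\E/t)+Ct^{-5/2}$. This proves \eqref{E0}. For \eqref{ES}, multiply by $\chi_S^2$ before integrating, and apply the Poincar\'e inequality to $\chi_SV$. The derivatives of $\chi_S$ are $O(1/t)$.
\end{proof}

\begin{lemma}\label{ext}
For $R\ge0$,
\[
\|g\|_{H^1(x<2\la_-t-R)}\lesssim(t+R)^{-\alpha},\qquad \|g\|_{H^1(x>x_S+R)}\lesssim(t+R)^{-\alpha}+e^{-c_0R}.
\]
\end{lemma}
\begin{proof}
Repeat Step 1 with $\bar f$ replaced by $M(U_+)$, with $a=1$ and $\rho=0$. This is allowed for all $t\ge0$, and gives $\mathfrak e_t+\mathfrak f_x+c_0\fd\le0$. Here $\mathfrak e$ is comparable with $|f-M(U_+)|^2+|f_x|^2$, and $(\mathfrak e,\mathfrak f)=(\eta,q)+O(|U-U_+|\fd^{1/2}+\fd)$.

We multiply by weights $\omega$ with $|\omega_x|\le\beta\omega$, $\beta$ small. First take truncations of a weight that behaves like $x^{2\alpha}$ at $+\infty$ and like $e^{\beta x}$ at $-\infty$. Gronwall's inequality shows that the bound \eqref{mom} on $\R_+$ persists until $T_0$.

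Next fix $\sigma'\in(c(U_+),\sigma)$ and a final time $T$, and take
\[
\omega=\big(1+e^{-\beta(x-x_1(t))}\big)^{-1},\qquad x_1(t)=x_S(T)+R-\sigma'(T-t).
\]
If $y\ge y_1$ with $y_1$ large, then $q-\sigma'\eta\le-c_0|U-U_+|^2$, and so $\mathfrak f-\sigma'\mathfrak e\lesssim\fd$. If $y<y_1$, then $\mathfrak f-\sigma'\mathfrak e\lesssim1+\fd$. Since $x_1-x_S\ge R+c_0(T-t)$, we obtain
\[
\frac d{dt}\int\omega\mathfrak e\,dx\lesssim e^{-\beta R-c_0(T-t)} .
\]
At $T_0$ the integral is $O((T+R)^{-2\alpha})$. This proves the second bound. The first is proved in the same way, with $M(U_-)$, a decreasing weight and $\sigma'=\frac32\la_-$. In that case $q-\sigma'\eta\ge c_0|U-U_-|^2$ everywhere.
\end{proof}

\section{Higher order estimates}

Define
\[
e(t)=\sup_{T_0\le\tau\le t}(\tau/t)^{1/2}\big(\E(\tau)+\tau^{-1/2}\big),\qquad \fa(t)=e(t)^{3/4}+t^{1/2-\alpha}.
\]
Both functions are bounded, and $e\ge t^{-1/2}$. By \eqref{E0},
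\begin{equation}\label{slow}
-\tfrac12e\le te'\lesssim e,\qquad -\tfrac38\fa\le t\fa'\lesssim\fa,\qquad \int_{t/2}^tD\,d\tau\lesssim e .
\end{equation}

\begin{proposition}\label{high}
Let $D_2=D+\|V_{xx}\|^2+\|K_{xx}\|_\nu^2$. Then
\[
\av{D_2}\lesssim e,\qquad \|\chi_0g_x\|_{H^1}^2+\|\chi_0K\|^2\lesssim e^3,\qquad D_S+\|g_x\|_{H^1}^2+\|K\|^2\lesssim e^2 .
\]
In particular $\|g\|_\infty+\|g_x\|_\infty+|\dot X|\lesssim\fa$.
\end{proposition}

\begin{proof}
\emph{Step 1. Space derivatives.} The variables $\mathsf Y=(p,u,s)$ satisfy
\[
\mathsf Y_t+\mathcal A\mathsf Y_x+\mathsf Y'(U)\Pi G_x=0,\qquad \mathcal A\mathsf Y_x=(c^2u_{1x},p_x,0,0,0).
\]
The only nonconstant entry of $\mathcal A$ multiplies $u_{1x}$. So by \eqref{bg}, $\tilde{\mathsf Y}=\mathsf Y(U)-\mathsf Y(\bar U)=(\tilde p,\tilde u,\tilde s)$ solves
\[
\tilde{\mathsf Y}_t+\bar{\mathcal A}\tilde{\mathsf Y}_x+\mathsf Y'(U)\Pi K_x=r,\qquad |r|\lesssim|V|(|V_x|+t^{-1}+v^S_y)+|\Res|+|\dot X|v^S_y .
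\]
Differentiate this equation, \eqref{eqK} and \eqref{eqg}. Lemma \ref{kin} then applies to $(V^1,K_x,g_x)$, where $V^1=\mathsf Y'(U_\#)^{-1}\tilde{\mathsf Y}_x$, with
\begin{align*}
\rho={}&(|V_x|+|K|_\nu)(|V_x|+|V_{xx}|+|K_x|+|K_{xx}|)+\fb(|V_x|+|K|_\nu)\\
&+(t^{-1}+v^S_y)|V|+|\dot X|v^S_y+\rho_1,\qquad \|\rho_1\|\lesssim t^{-5/4}.
\end{align*}
Let $\fd^1$ be the corresponding dissipation. As macroscopic energy we use
\[
\eta^1=\frac{\tilde p_x^2+\bar c^2\tilde u_{1x}^2}{2\theta_\#c_\#^2}+\frac{\tilde u_{2x}^2+\tilde u_{3x}^2}{2\theta_\#}+\frac3{10}\tilde s_x^2=\big(\tfrac12+O(\eta_0)\big)V^1\cdot S_\#V^1 .
\]
Its hyperbolic terms form the exact derivative of a multiple of $\bar c^2\tilde p_x\tilde u_{1x}$. Hence, up to an $x$-derivative,
\[
\eta^1_t=V^1_x\cdot S_\#\Pi K_x+O\big(\eta_0\fd^1+(t^{-1}+v^S_y)|V^1|^2+\fb|V^1|(|K_x|+|r|)+|V^1_x||r|\big).
\]
Add \eqref{kinineq}, multiply by $\chi^2$ with $\chi=\chi_0$ or $\chi=1$, and integrate. The resulting energy $\E_\chi$ is comparable with $\|\chi g_x\|^2+\|\chi g_{xx}\|^2$, up to an additive $O(\|\chi\fb V\|^2)$. For the quadratic part of $r$ we use, with any $\ve_1>0$,
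\begin{equation}\label{GN}
\|\chi|V||V^1|\|^2\lesssim\E\,\|\chi V^1\|\,\|(\chi V^1)_x\|\le\ve_1\|(\chi V^1)_x\|^2+C\E^2\|\chi V^1\|^2 .
\end{equation}
For the cutoff terms we use $|\chi\chi_x|\fd^1\le\ve_1\chi^2\fd^1+Ct^{-2}\fd^1$. The first product in $\rho$ is handled by $\sup_x(|V_x|+|K|_\nu)^2\lesssim\varpi$. We obtain
\begin{equation}\label{E1}
\E_\chi'+c_0\int\chi^2\fd^1dx\lesssim\varpi\big(\E_\chi+C\|\chi\fb V\|^2\big)+e^2D+t^{-2}(e+\varpi),
\end{equation}
with an additional term $D$ on the right if $\chi=1$.

Multiply by $t^3$. The terms $\E_\chi/t$ are bounded by $t^{-1}(D+e/t+\int\chi^2\fd^1)$, and the integrable part of $\varpi$ is treated by Gronwall's inequality. The case $\chi=1$ gives $\av{D_2}\lesssim e$. The case $\chi=\chi_0$ gives
\[
\|\chi_0g_x\|_{H^1}^2+\av{\textstyle\int\chi_0^2\fd^1dx}\lesssim e^3 .
\]
Testing \eqref{eqK} with $\chi_0^2K$ gives
\[
\frac d{dt}\|\chi_0K\|^2+c_0\|\chi_0K\|_\nu^2\lesssim e^3+\|\chi_0K_x\|_\nu^2 .
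\]
Hence $\|\chi_0K\|^2+\int_{t-1}^t\|\chi_0K\|_\nu^2\lesssim e^3$.

\emph{Step 2. The derivative along the shock.} On the support of $\chi_S$ let $\Dt=\pa_t+\sigma\pa_x$ and
\[
V^2=\Dt U+\Xi U^S_y,\qquad K^2=\Dt G+\Xi G^S_y,\qquad h=M'(U)V^2+K^2 .
\]
The superscripts are indices, and $\Xi(t)$ is chosen so that $V^2$ satisfies \eqref{orth}. Then
\[
\Dt(V,K)=(V^2,K^2)+(\dot X-\Xi)(U^S_y,G^S_y).
\]
Differentiating \eqref{orth} gives $(\dot X-\Xi)\int v^S_y\,\bl_3\cdot U^S_y=-\dot X\int v^S_y\,\bl_3\cdot V_x$. Thus $|\dot X-\Xi|\lesssim D_S$ and $\Xi^2\lesssim D_S$.

The pair $\Dt(U,G)$ solves the linearization of \eqref{mm} at $(U,G)$. The pair $(U^S_y,G^S_y)$ solves the linearization at the profile, up to a term with factor $\dot X$. So $(V^2,K^2)$ solves the linearization at $(U,G)$ with source
\[
\dot\Xi(U^S_y,G^S_y)+O_*\big(|\Xi|v^S_y(|\dot X|+|g|_\nu+|g_x|_\nu)\big).
\]
In particular
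\begin{gather*}
V^2_t+(\bar AV^2+\Pi K^2)_x=\dot\Xi U^S_y+r_x,\\
r=(\bar A-A(U))V^2+\Xi(A(U)-\bar A-\dot X)U^S_y .
\end{gather*}
Lemma \ref{kin} applies to $(V^2,K^2,h)$ with
\[
\rho=v^S_y(|V^2|+|\dot\Xi|)+(|K|_\nu+|g_x|_\nu)(|h|+|h_x|)+|V^2||g_{xx}|_\nu+|\Xi|v^S_y\Big(|\dot X|+\sum_{k\le2}|\pa_x^kg|_\nu\Big).
\]
Let $D_h$ be defined as $D_S$, with $(V^2,K^2)$ in place of $(V,K)$. We repeat the proof of \eqref{ES}, with $\eta$, $q$ and $F(U|\bar U)$ replaced by their quadratic parts evaluated at $V^2$. Step 3 of that proof applies with $\dot\Xi$ in place of $\dot X$, and now gives $\delta_S\dot\Xi^2\le C_0D_h+C\Xi^2D_S$. The term $r_x$ is integrated by parts, and $r$ is estimated as in \eqref{GN}, using $\|\chi_SV^2\|^2\lesssim D$. For an energy $\E_h$ comparable with $\|\chi_Sh\|^2+\|\chi_Sh_x\|^2$ we find
\[
\E_h'+c_0D_h\lesssim\varpi\E_h+(e^2+D_S)D_2+t^{-2}\varpi .
\]
Let $\mathfrak s(t)=\sup_{\tau\le t}(\tau/t)D_S(\tau)$. As in Step 1,
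\begin{equation}\label{Eh}
\E_h+\av{D_h}\lesssim e^3+e\,\mathfrak s .
\end{equation}
The formula for $\Dt(V,K)$ gives $|D_S'|\lesssim D_S^{1/2}D_h^{1/2}+D_S^{3/2}+D/t$. Therefore
\begin{equation}\label{DS}
D_S\lesssim\av{D_S}^{1/2}\av{D_h}^{1/2}+\av{D_S^{3/2}}+e/t .
\end{equation}
It follows that $\mathfrak s\lesssim e^2+e\,\mathfrak s^{1/2}$, and so $\mathfrak s\lesssim e^2$.

\emph{Step 3. Conclusion.} We now have $\int_{t-1}^tD\lesssim e^2$ and $\|\fb V\|^2\lesssim e^2$. For $\chi=1$ the dissipation in \eqref{E1} controls $\E_\chi$ up to $C(D+e/t)$. Hence $\E_\chi\lesssim e^2$. Finally $\|g\|_\infty^2\lesssim\|g\|\,\|g_x\|\lesssim e^{3/2}$.
\end{proof}

\section{Estimates on the anti-derivatives}

In this section we prove Proposition \ref{P1}. We work in the region
\[
\Omega=\{2\la_-t\le x\le x_S(t)\}.
\]
The letter $m$ denotes any nonnegative function of $t$ with $\av m\lesssim\fa$. Examples are $D_2$, $\fa/t$, $t^{-3/2}$ and $\sup_x(|g_x|+|K|)^2$. We fix a small $\beta>0$, so that $|U^S-U^*|+v^S_y\lesssim e^{\beta y}$ in $\Omega$. By Proposition \ref{high}, every error in Lemma \ref{CE} or in a first-order term which carries one of these two factors is $O(\fa e^{\beta y})$.

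Let $\hat U=U^R+\Theta\br_0-U_*$. A hat means evaluation at $\hat U$, and $\bl_\pm$ are evaluated at $\hat U$ unless otherwise stated. Put
\[
W=\int_{-\infty}^xV\,dx,\qquad H=\int_{-\infty}^x\Theta\eta\,dx .
\]
Then $0\le H\lesssim e$. By \eqref{rel} with $a=\Theta/\theta_\#$ and Step 2 of its proof,
\begin{equation}\label{H}
H_t=-\Theta q+O(|V||K|+m).
\end{equation}
By Lemma \ref{ext}, with $R$ a multiple of $\log(2+1/e)$ on the right, $V$ has $L^1$ norm $O(\fa)$ outside $\Omega$. Here we used $|V|\lesssim(1+|y|)^{1/2}D_S^{1/2}$ for $0<y<R$. In particular $|W|\lesssim\sqrt t$. By \eqref{res}, $\int\Res\,dx=O(t^{-3/2})$. So \eqref{eqV} gives, for a constant vector $\mathbf m$,
\begin{equation}\label{RH}
W(t,2\la_-t)=O(\fa),\qquad W(t,x_S)=\mathbf m+X[U]+O(\fa).
\end{equation}
We also note that $|X|\lesssim\sqrt t$, because $\av{\dot X^2}\lesssim1$.

\subsection{Emission from the fan}
Let $\mathfrak L$ be the space of covector functions $\ell$ on $[\la_-,\la_*]$ such that $\ell\cdot\br_1=0$ and $\ell'$ is parallel to $\bl_1$. They are extended as constants outside this interval. Put
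\[
j_\ell=\int_{\la_-}^{\la_*}\ell'\cdot B\br_1\,d\la,\qquad
\mathfrak s_\ell(\zeta)=\mathbf 1_{[\la_-,\la_*]}\,\ell\cdot B\br_1-\int_{-\infty}^\zeta\ell'\cdot B\br_1\,d\la .
\]
The following lemma is proved in the Appendix.

\begin{lemma}\label{cov}
Let $\varrho=\sqrt{\theta_*/\theta}$ and $\gamma=3p_*(1-\varrho)/(c_*\theta_*)$ along the rarefaction curve. A basis of $\mathfrak L$ is
\[
\ell^0=\theta_*\nabla s,\qquad \nabla u_2,\qquad \nabla u_3,\qquad \ell^+=\varrho^2\bl_++\gamma\ell^0 .
\]
The linear system
\begin{equation}\label{lin}
\ell(\la_*)\cdot\bw_1=j_\ell\ \ (\ell\in\mathfrak L),\qquad \bl_\pm(U_*)\cdot(\bw_2-\bw_1)=0,\qquad \bw_2-\fx[U]=0
\end{equation}
for $(\bw_1,\bw_2,\fx)\in\R^{11}$ is invertible. Its solution has the value $\fx$ of \eqref{const}, and $\ell^0(\la_*)\cdot(\bw_2-\bw_1)=\mathfrak m$. Also $|\bw_1|\le C_0\delta_R$.
\end{lemma}

We call $\ell^0,\nabla u_2,\nabla u_3$ the \emph{stationary} covectors. For $\ell\in\mathfrak L$, evaluated at $w(t,x)$, let
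\[
W_\ell=\int_{-\infty}^x(\ell\cdot V-\ell_x\cdot k_0)\,dx .
\]
We claim that in $\Omega$
\begin{equation}\label{Wl}
\pa_tW_\ell+\ell\cdot J=t^{-1}\mathfrak s_\ell(\zeta)+O\big(|V|/t+\Lambda/t+\fa e^{\beta y}+m\big).
\end{equation}
Indeed, by \eqref{res} and $\ell\cdot\br_1=0$, we have $-\int^x\ell\cdot\Res=t^{-1}\mathfrak s_\ell+O(\Lambda/t+t^{-3/2})$. It remains to estimate
\[
\int_{-\infty}^x\big(\ell_t\cdot V+\ell_x\cdot J-\pa_t(\ell_x\cdot k_0)\big)dx .
\]
Since $\ell'$ is parallel to $\bl_1$, the inviscid linear part of the integrand is $(w_t+ww_x)\ell'\cdot V$. Its integral is $O(t^{-5/4}e^{1/2})=O(e/t)$. The quadratic part also gives $O(e/t)$. In $\ell_x\cdot\Pi K$ we use Lemma \ref{CE}. The term $\pa_tk_0$ cancels, and we integrate $\bar BV_x$ and $\pa_xk_1$ by parts, using $\|\ell_{xx}\|+\|\ell_{xt}\|\lesssim t^{-5/4}$. The boundary terms are $O((|V|+|K|)/t)$. This proves \eqref{Wl}.

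To the right of the fan, $n_\ell=\ell\cdot W-W_\ell$ does not depend on $x$. The same computation gives
\begin{equation}\label{nl}
n_\ell'(t)=j_\ell/t+O(m).
\end{equation}

\subsection{The leading part and the remainders}
For $\zeta<0$ the matrix $A(U^r)-\zeta$ is invertible on $\R^5/\R\br_1$. Define $\mathbf v(\zeta)$, modulo $\br_1$, by $\ell\cdot(A-\zeta)\mathbf v=\mathfrak s_\ell$ for all $\ell\in\mathfrak L$. Put $P_\ell(\zeta)=\int_{-\infty}^\zeta\ell\cdot\mathbf v$. Then
\[
\pa_tP_\ell+t^{-1}\ell\cdot A\mathbf v=t^{-1}\mathfrak s_\ell,\qquad \pa_xP_\ell=t^{-1}\ell\cdot\mathbf v .
\]
For $\zeta>\la_*$ we have $\mathfrak s_\ell=-j_\ell$, and so $P_\ell=\ell\cdot\log|\zeta-A(U_*)|\,\bw_1+\mathrm{const}$. Between the fan and the shock put
\[
W^m=\begin{cases}\log|x-tA(U_*)|\,\bw_1+\bn_1(t),&\la_*t<x<0,\\ \log|x-tA(U^*)|\,\bw_2+\bn_2(t),&0<x\le x_S .\end{cases}
\]
The logarithms are matrix functions, and they solve the linearized Euler equations. We determine $\bn_1,\bn_2$ and a number $X_1(t)$ by three requirements:
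\begin{itemize}
\item $\ell\cdot W^m=n_\ell+P_\ell$ for $x<0$ and $\ell\in\mathfrak L$;
\item $\bl_\pm(U_*)\cdot W^m$ are continuous at $x=0$;
\item $W^m(t,\sigma t)=\mathbf m+(\fx\log t+X_1)[U]$.
\end{itemize}
By \eqref{lin} the explicit multiples of $\log t$ cancel. What remains is the system \eqref{lin} for $(\bn_1,\bn_2,X_1)$, with a right side that is affine in $n_\ell-j_\ell\log t$. By \eqref{nl},
\begin{equation}\label{nprime}
|\bn_1'|+|\bn_2'|+|X_1'|\lesssim m,\qquad |\bn_1|+|\bn_2|\lesssim\log t .
\end{equation}

We now regularize, keeping the same notation. The corners of $P_\ell$ at the edges, and those of $\bl_\pm(U_*)\cdot W^m$ at $x=0$, are rounded on the scale $\sqrt t$. This changes first derivatives by $O(\Lambda/t)$ and makes second $x$-derivatives $O(t^{-3/2})$ there. For stationary $\ell$ we replace $\ell\cdot W^m$ by
\begin{equation}\label{blend}
(1-Z)\,\ell\cdot(\mathsf L\bw_1+\bn_1)+Z\,\ell\cdot(\mathsf L\bw_2+\bn_2),\qquad Z=\frac{\Theta-\theta_*}{\theta^*-\theta_*}.
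\end{equation}
Here $\mathsf L-\frac12\log t$ is a smooth function of $x/\sqrt t$, and $\mathsf L=\log|x|$ for $|x|\ge\sqrt t$.

Put $R_\ell=W_\ell-P_\ell$ for $\zeta\le\la_*/2$. It is continued by $\ell\cdot(W-W^m)$ for $\zeta\ge\la_*/2$. The unknowns that we estimate are
\begin{align*}
R_+&=\begin{cases}R_{\ell^+}-\gamma(w)R_{\ell^0},&\zeta\le\la_*/2,\\ \bl_+\cdot(W-W^m),&\zeta\ge\la_*/2,\end{cases}\\
R_-&=\bl_-\cdot(W-W^m)\quad\text{for }x\ge\la_*t+\sqrt t,\\
R_1&=\bl_1(w)\cdot W\quad\text{for }\zeta\le\la_*/2,\\
R_0&=\text{any one of }R_{\ell^0}-H,\ R_{\nabla u_2},\ R_{\nabla u_3}.
\end{align*}
On the left boundary of $\Omega$ the functions $R_+,R_1,R_0$ are $O(\fa)$. At the shock, \eqref{RH} gives
\[
W-W^m=(X-\fx\log t-X_1)[U]+O(\fa).
\]
Since $[U]=\delta_S(\br_3+O(\delta_S))$, it follows that at $x=x_S$
\begin{equation}\label{refl}
|R_-|+|R_0|\le C_0\delta_S|R_+|+C\fa,\qquad |X-\fx\log t-X_1|\lesssim|R_+|+\fa .
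\end{equation}

Let $\Delta$ be the distance from $x$ to $[\la_-t,\la_*t]$, and let $\mathbf 1_F$ be the indicator of the support of $w_x$. Put
\[
\mathcal C=C_0\delta_Ct^{-1/2}\Lambda_0(|R_+|+|R_-|)\mathbf 1_{|\zeta|\le c_*/2}.
\]

\begin{lemma}\label{scalar}
For $i\in\{+,-,1,0\}$ there are $N_i=O(|V|+|K|)$ and $r_i$ such that
\[
\|(N_{i,x},r_i)\|_{H^1}\lesssim e,\qquad \av{\|(N_{i,x},r_i)\|_{H^1}^2}\lesssim e,
\]
and
\begin{equation}\label{Li}
\Lc_i(R_i-N_i)=\pa_xr_i+S_i,\qquad \Lc_i=\pa_t+\la_i\pa_x-\pa_xd_i\pa_x .
\end{equation}
The speeds are $\la_i=\hat c,-\hat c,w$ for $i=+,-,1$, and $|\la_0|\le C_0\delta_0t^{-1/2}$. The $d_i$ are smooth positive functions of $\hat U$, and $d_1=\bl_1\cdot B\br_1$. With $S^\circ=|V|^2+\Lambda/t+\fa e^{\beta y}+m$,
\begin{gather*}
|S_+|\le\mathcal C+C\big(S^\circ+\mathbf 1_F|R_{\ell^0}|/t\big),\qquad |S_-|\le\mathcal C+C(S^\circ+\Delta^{-2}),\qquad |S_1|\lesssim S^\circ+1/t,\\
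|S_0|\lesssim(t+x^2)^{-1}+(\Lambda_{\la_-}+\Lambda_{\la_*})/t+\fa e^{\beta y}+S_0',
\end{gather*}
where
\[
S_0'=(|V|+|K|+t^{-1/2})(|g_x|+|K|+t^{-1/2}|V|)+t^{-1/2}\Lambda_0\sum_\pm|\bl_\pm\cdot V|+m .
\]
\end{lemma}

In the rest of the paper $\la_-$ still denotes the left edge of the fan; the speed of $R_-$ is written $-\hat c$ or $\la_i$.

\begin{proof}
We start from \eqref{Wl} or from the integral of \eqref{eqV}. We expand $F(U)-F(\bar U)$ around $\hat U$ and insert Lemma \ref{CE}. The terms $\pa_tk_0+\pa_xk_1$ go into $N_i$ and $r_i$.

Let $i\ne0$, and let $\bl$ be the relevant left eigenvector; for $R_+$ in the fan it is $\varrho^2\bl_+$. The linear inviscid flux gives the transport term, and the equations for $P_\ell$ and $W^m$ cancel the explicit source. For $R_1$ nothing is subtracted and the source is $O(1/t)$. Products such as $|V||V_x|$ and $t^{-1/2}\Lambda_0|V|$ are $O(S^\circ)$.

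Derivatives of the covectors produce three terms.
\begin{itemize}
\item At the contact, $\bl_\pm$ annihilate the fixed kernel of $\hat A$. Their derivatives are therefore combinations of $\bl_\pm$, which gives $\mathcal C$.
\item The derivatives of $\gamma(w)$ give $\mathbf 1_F|R_{\ell^0}|/t$.
\item By \eqref{rar}, $\Lc_1\bl_1=O(t^{-3/2})$, and $|W|\lesssim\sqrt t$.
\end{itemize}
The term $\Delta^{-2}$ is the second derivative of $\bl_-\cdot W^m$.

For the viscous flux write $\bl\hat B=d_i\bl+\mathbf q(\la_i-\hat A)$ with a smooth covector $\mathbf q$. By \eqref{eqV},
\[
(\la_i-\hat A)V_x=(\pa_t+\la_i\pa_x)V+\Pi K_x+O(S^\circ).
\]
So we add $\mathbf q\cdot V$ to $N_i$, and $\mathbf q\cdot\Pi K+d_iN_{i,x}$ to $r_i$. The bounds on $N_{i,x}$ and $r_i$ follow from Proposition \ref{high}.

For $R_0=R_{\nabla u_j}$ the viscous flux is $\mu u_{jx}/v$. We take $d_0=\mu(\hat\theta)/\hat v$ and $\la_0=\pa_xd_0$. The $u_j$-entries of $\bw_1,\bw_2$ vanish and those of $\bn_1,\bn_2$ are constant. So \eqref{blend} has residual $O(\Lambda_0/t)$.

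For $R_0=R_{\ell^0}-H$, equation \eqref{H} shows that the inviscid flux is $(\ell^0-\Theta\nabla s(\bar U))\cdot(F(U)-F(\bar U))$. This is $O(S_0'+\fa e^{\beta y})$. For the viscous flux at the contact we use
\[
\frac{\kappa\theta_x}v=p\,\pa_x\!\int^\theta\frac{3\kappa}{2\theta}\,d\theta,\qquad
\theta-\bar\theta=\tfrac35\big(\ell^0\cdot V+\hat v(p-\bar p)\big)+O(|V|^2+t^{-1/2}|V|).
\]
They give
\[
\ell^0\cdot\big(B(U)U_x-\bar B\bar U_x\big)=\pa_x(d_0\,\ell^0\cdot V)+\mathfrak c\,(p-\bar p)_x+O(S_0'+\fa e^{\beta y}),\qquad d_0=\frac{3\kappa(\hat\theta)}{5\hat v},
\]
with a coefficient $\mathfrak c$ that is a smooth function of $(w,\Theta)$. The same formula holds in the fan, where all derivatives of the coefficients are $O(1/t)$. By the momentum equation, $(p-\bar p)_x$ equals $-(u_1-\bar u_1)_t$ up to an entry of $\Pi K_x$ and $O(\fa e^{\beta y}+m)$. So this term goes into $N_0$ and $r_0$ as before. Here $\la_0=0$, and $\Lc_0Z=0$ by \eqref{Theta}. Hence \eqref{blend} has residual $O((t+x^2)^{-1}+m)$, without a logarithm.
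\end{proof}

\subsection{Bounds for the remainders}
\begin{proposition}\label{anti}
The following bounds hold in $\Omega$.
\begin{itemize}
\item[(i)] $|R_+|\lesssim\fa$ and $|X-\fx\log t-X_1|\lesssim\fa$.
\item[(ii)] $|R_1|\lesssim\log t$. Where $\Delta\ge\sqrt t\log t$, both $R_-$ (right of the fan) and $R_1$ (left of it) are
\[
O\big(\fa\,(t/\Delta)^{7/16}+\sqrt t\log^2t/\Delta\big).
\]
\item[(iii)] $\|R_0\|\lesssim t^{1/2}\fa+t^{1/4}$. On $\zeta\le\la_*/2$ and on $\zeta\ge\sigma/2$ the term $t^{1/4}$ can be omitted.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathcal G_\la=\arctan\sinh((x-\la t)/\sqrt t)$. It is bounded, and
\begin{equation}\label{ghost}
(\pa_t+\la_i\pa_x)\mathcal G_\la=\big(\la_i-\tfrac12(\la+\zeta)\big)t^{-1/2}\Lambda_\la,\qquad |\pa_x^2\mathcal G_\la|\le\Lambda_\la/t .
\end{equation}

\emph{Step 1. The stationary families in $L^2$.} Put $\hat R=R_0-N_0$. Then $|\hat R_x|+|r_0|\lesssim\fa$ by Proposition \ref{high}. Let $\omega$ be $\exp(-\mathcal G_{\la_-}-\mathcal G_{\la_*})$ times one of
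\begin{equation}\label{weights}
\big(1+e^{\beta(x-\la_*t/2)}\big)^{-1},\qquad 1,\qquad \big(1+e^{-\beta(x-\sigma t/4)}\big)^{-1}.
\end{equation}
Up to exponentially small terms, $-\omega_t\ge c_0t^{-1/2}(\Lambda_{\la_-}+\Lambda_{\la_*})\omega$, and $\omega_x^2/\omega$ is a small multiple of $|\omega_t|$. For the second and third weights we assume for the moment that
\begin{equation}\label{later}
|R_\pm|\lesssim\fa\quad\text{for }\zeta\ge\la_*/2 .
\end{equation}
For the first weight no assumption is needed, since it is exponentially small at the contact and at the shock.

Test \eqref{Li} with $\omega\hat R$. The boundary terms are $O(\fa^2)$ by \eqref{refl}. The source $\fa e^{\beta y}$ contributes $O(\fa^2+\fa\|\omega^{1/2}\hat R_x\|)$. The edge sources are absorbed by $\int|\omega_t|\hat R^2$, at the cost $O(1/t)=O(\fa^2)$. Thus
\begin{equation}\label{L2}
\begin{aligned}
\frac d{dt}\int\omega\hat R^2+c_0\int\big(\omega\hat R_x^2+|\omega_t|\hat R^2\big)\le{}&\frac{C_0\delta_0^2}t\int\omega\hat R^2+C\fa^2\\
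&+C\|\omega^{1/2}\hat R\|\,\big\|\omega^{1/2}\big(S_0'+(t+x^2)^{-1}\big)\big\| .
\end{aligned}
\end{equation}
We claim that
\begin{equation}\label{S0}
\av{\|\omega^{1/2}S_0'\|}\lesssim t^{1/2}\fa .
\end{equation}
The first term of $S_0'$ has $L^2$ norm $O(e^{1/2}(D_2+e/t)^{1/2})$, and the last has norm $O(t^{1/2}m)$. Both are admissible. For the middle term note that $\bl_\pm\cdot V=R_{\pm,x}+O(t^{-1/2}\fa)$ near the contact. An integration by parts and \eqref{later} give
\[
\|\Lambda_0\,\bl_\pm\cdot V\|^2\lesssim\fa\,t^{1/4}(D+e/t)^{1/2}+t^{-1/2}\fa^2 .
\]
The mean of the right side over $[t/2,t]$ is $O(\fa\,t^{-1/4}e^{1/2}+\fa^2)=O(\fa^2)$. This proves \eqref{S0}.

Now $\fa(\tau)\le(t/\tau)^{3/8}\fa(t)$ for $\tau\le t$, and $C_0\delta_0^2$ is small. So \eqref{L2} gives, for the first and third weights,
\begin{equation}\label{L2b}
\int\omega\hat R^2+\av{\textstyle\int(\omega\hat R_x^2+|\omega_t|\hat R^2)}\lesssim t\fa^2 .
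\end{equation}
For the second weight $t^{1/2}$ is added on the right, because $\|(t+x^2)^{-1}\|\lesssim t^{-3/4}$. Thus (iii) will follow from \eqref{later}.

For the first weight and $R_0=R_{\ell^0}-H$, define
\[
H_0=(t\fa)^{-1}\int_{2\la_-t}^x\omega\hat R^2dx=O(\fa).
\]
The estimates above show that $(\omega\hat R^2)_t-\big(2\omega\hat R(d_0\hat R_x+r_0)\big)_x$ has an $L^1$ norm whose $\av{\cdot}$ is $O(t\fa^2)$. Since $|\hat R_x|+|r_0|\lesssim\fa$ and $\beta$ is small, it follows that
\begin{equation}\label{H0}
\Lc_+H_0\ge c_0H_{0,x}-m,\qquad \mathbf 1_F|R_{\ell^0}|/t\lesssim H_{0,x}+\fa/t .
\end{equation}

\emph{Step 2. Removing $\pa_xr_i$.} For $i\ne0$ solve, on the whole line,
\[
(\Lc_i+C_1/t)\varphi_i=\pa_xr_i,\qquad \varphi_i(T_0)=0,
\]
with $C_1$ large. Test with $\varphi_i/|\la_i|$, using $|\pa_t\la_i|+|\pa_x\la_i|^2\lesssim1/t$, and then with $\varphi_{i,xx}$. This gives
\[
\|\varphi_i\|^2+\av{\|\varphi_{i,x}\|_{H^1}^2}\lesssim e .
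\]
We use the local boundedness theorem for uniformly parabolic equations with bounded coefficients \cite[Chapter III, \S8]{LSU}. On a unit cylinder it bounds $|\varphi|$ in the interior by the $L^2$ norm of $\varphi$ and the $L^\infty_tL^2_x$ norm of $r$. Apply it on a cylinder of width $L=e^{-1/2}\le t^{1/4}$ and duration $L^2$ around a characteristic $\dot x=\la_i$. The rescaled coefficients are bounded. Therefore
\[
\|\varphi_i\|_\infty\lesssim L^{-1/2}e^{1/2}+L^{1/2}e\lesssim\fa .
\]

\emph{Step 3. Removing the quadratic and layer terms.} Let $\tau_i=\operatorname{sign}\la_i$. Since $\la_i$ is an extreme eigenvalue,
\[
\tau_i(\la_i\eta-q)\ge c_0|V|^2-C|\bl_i\cdot V|^2-C\fa e^{\beta y}.
\]
By \eqref{H}, it follows that
\[
\Lc_i(\tau_iH)\ge c_0|V|^2-C|\bl_i\cdot V|^2-C\fa e^{\beta y}-m .
\]
By the Lax inequality and $\dot X\to0$, we have $\Lc_i(\tau_i\fa e^{\beta y})\ge c_0\fa e^{\beta y}$ near the shock, for $\beta$ small. Let $\mathcal G^i$ be $\mathcal G_{\la_-}+\mathcal G_{\la_*}+\mathcal G_0$, $\mathcal G_0$ and $0$ for $i=+,-,1$. By \eqref{ghost} and $\fa\ge t^{-1/2}$, a multiple of $\Lc_i(\tau_i\fa\mathcal G^i)$ dominates the corresponding terms $\Lambda_\la/t$, up to $O(\fa/t)$. The other layer terms are $O(\Delta^{-2})$ for $i=-$ and $O(1/t)$ for $i=1$. Finally $\av m'=m-3\av m/t$.

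For either sign, set
\[
R^\sharp=\pm(R_i-N_i-\varphi_i)-C_2\tau_iH-C_3H_0-C_4\tau_i\fa\,(\mathcal G^i+e^{\beta y})-\av m .
\]
Here $C_3=0$ unless $i=+$. The constants $C_2,C_3,C_4$ and the function $m$ are chosen large, in this order. Then $R^\sharp=\pm R_i+O(\fa)$.

It remains to estimate $C|\bl_i\cdot V|^2$. Up to a bounded factor, $\bl_i\cdot V$ is $R^\sharp_x$ plus terms of two kinds.
\begin{itemize}
\item The first kind consists of $N_{i,x}$, $\varphi_{i,x}$, and terms of size $1/t$, $1/\Delta$ or $t^{-1/2}$ for $i=+,-,1$ respectively. Their squares are already among the sources.
\item The second kind consists of $\mathcal C$, of $\mathbf 1_F|R_{\ell^0}|/t$, and of the $x$-derivatives of the other correctors. Each of these is bounded by a multiple of $\mathcal C$, of $\fa/t$, or of one of the good terms.
\end{itemize}
Now $|\bl_i\cdot V|^2\lesssim\|V\|_\infty|\bl_i\cdot V|$ and $\|V\|_\infty\to0$. So the terms of the second kind enter with a factor $o(1)$, and they are absorbed. Hence for every $\ve_1>0$ there is $T_1$ such that, for $t\ge T_1$,
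\begin{equation}\label{sub}
\Lc_iR^\sharp\le\min\big(C|R^\sharp_x|^2,\ \ve_1|R^\sharp_x|\big)+2\mathcal C+C\fa/t+
\begin{cases}0,&i=+,\\ C\Delta^{-2},&i=-,\\ C/t,&i=1.\end{cases}
\end{equation}
The comparison principle applies to \eqref{sub}. Indeed, the difference between $R^\sharp$ and a barrier satisfies a linear inequality with bounded drift, and one tests it with its positive part.

For $i=+$ all terms of $R^\sharp$ other than $C_4\fa e^{\beta y}$ vary by $O(\fa)$ on $[x_S-1,x_S]$. So for $C_4$ large,
\begin{equation}\label{out}
R^\sharp(t,x_S)<R^\sharp(t,x_S-1).
\end{equation}

\emph{Step 4. The acoustic families.} Let
\[
\Psi_\pm=\fa\,(c^*\mp\zeta)^{-3/4}e^{\pm\mathcal G_0}.
\]
We use $\Psi_+$ in $\Omega$ and $\Psi_-$ for $\zeta\ge\la_*/2$. In these regions $(\hat c\mp\zeta)/(c^*\mp\zeta)\ge1-C_0\delta_0$. By \eqref{slow} and \eqref{ghost}, for $\ve_1$ small and $T_1$ large,
\[
\Lc_\pm\Psi_\pm-\ve_1|\Psi_{\pm,x}|\ge\Big(\frac1{4t}+\frac{\Lambda_0}{C_0\sqrt t}\Big)\Psi_\pm .
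\]
Fix $T$, and let $\mathsf N$ be the supremum of $|R_\pm|/\Psi_\pm$ over these regions for $T_1\le t\le T$. We compare $R^\sharp$ with
\[
(C+C_0\delta_0^{1/4}\mathsf N)\,\Psi_\pm .
\]
This is a supersolution of \eqref{sub}, because $\Psi_+/\Psi_-$ lies between $1/C_0$ and $C_0$ on the support of $\mathcal C$. It dominates $R^\sharp$ at $t=T_1$. We check the lateral boundaries.
\begin{itemize}
\item For $i=+$, the left boundary value is $O(\fa)$. A positive maximum of the difference cannot lie at $x_S$, by \eqref{out} and because $\Psi_+$ increases in $x$.
\item For $i=-$, at the shock $\Psi_+\le C_0\delta_S^{-3/4}\Psi_-$. So \eqref{refl} gives $|R_-|\le(C+C_0\delta_S^{1/4}\mathsf N)\Psi_-$ there.
\item For $i=-$, the ray $\zeta=\la_*/2$ is an outflow boundary. Subtract $C\fa e^{-\beta(x-\la_*t/2)}$ from $R^\sharp$. This preserves \eqref{sub}, with $\ve_1|R^\sharp_x|$ as its first term, and gives the analogue of \eqref{out} on the ray. Since $\Psi_-$ decreases in $x$, a positive maximum cannot lie on the ray.
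\end{itemize}
Hence $\mathsf N\le C+C_0\delta_0^{1/4}\mathsf N$, with $C$ independent of $T$. This proves \eqref{later} and the bound on $R_+$. So (iii) holds, and (i) follows from \eqref{refl}.

\emph{Step 5. The fan and its edges.} On the rays $\zeta=2\la_-$ and $\zeta=\la_*/2$ we now have $|R_1|\lesssim\log t$, by \eqref{nprime}. Comparison with $C\log t$ in \eqref{sub} gives the same bound between them.

On the two regions between these rays where $\Delta\ge\sqrt t\log t$, use
\[
\Psi=C_5\big(\fa\,(t/\Delta)^{7/16}+\sqrt t\log^2t/\Delta\big).
\]
To the left of the fan the coefficients are constant and the term $C/t$ in \eqref{sub} is absent. So on both sides the source is $O(\fa/t+\Delta^{-2})=O(\Psi/(C_5t))$. Since $\Delta$ is constant along characteristics, $(\pa_t+\la_i\pa_x)\Psi\ge\Psi/(16t)$. Also $|\Psi_{xx}|\lesssim\Psi/(t\log^2t)$. Where $\Psi<R^\sharp$ we have $\Psi\lesssim\log t$, and there $\Psi_x^2\lesssim\Psi/(t\log t)$. These constants do not depend on $C_5$. For $C_5$ large, $\Psi\ge R^\sharp$ on the parabolic boundary. This proves (ii).
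\end{proof}

\subsection{Proof of Proposition \ref{P1}}
On $x>x_S$ and on $x<2\la_-t$ we have $\int|V|^2dx\lesssim\fa\|V\|_\infty$. In $\Omega$, each characteristic component $\phi$ of $V$ that occurs in $\mathcal N$ has the form $\phi=R_x+\mathfrak p$ on finitely many intervals, with $\|\mathfrak p\|\lesssim t^{-1/4}\log t$. Here $R$ is $R_\pm$, $R_1$, or $R_\ell$ with $\ell$ stationary; within $\sqrt t\log t$ of an edge we use $R_1$ for the first family. By Proposition \ref{anti},
\[
\|R\|\lesssim t^{1/2}\fa+t^{1/4}\log^2t,
\]
and $|R|\lesssim\log t$ at the endpoints of the intervals. Moreover $|\phi_x|\lesssim|V_x|+|V|/t$, with an extra term $t^{-1/2}\Lambda_0|V|$ only for the acoustic components, for which $|R|\lesssim\fa$ at the contact. Integrate $\int\phi R_x$ by parts, and use $\|V\|_\infty\le t^{1/4}\|V_x\|+t^{-1/4}\|V\|$. This gives
\begin{equation}\label{N}
\mathcal N\lesssim\big(t^{1/2}\fa+t^{1/4}\log^2t\big)\|V_x\|+t^{-1/4}\log^2t\,\|V\| .
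\end{equation}
Inserting this in \eqref{E0},
\begin{equation}\label{final}
\E'+c_0D+\frac5{8t}\E\lesssim t^{-1/2}\fa\|V_x\|+t^{-3/2}\log^4t .
\end{equation}
Since $\fa$ is bounded and $\int\|V_x\|^2dt<\infty$, we first get $\E\to0$, and so $e\to0$.

Next apply Young's inequality to the first term on the right of \eqref{final}. It is replaced by
\[
\fa^2/t\lesssim o(1)\,e/t+t^{-2\alpha}.
\]
Integrate, using $e(\tau)\le(t/\tau)^{1/2}e(t)$:
\[
t^{1/2}\E(t)\le o(1)\,t^{1/2}e(t)+C\big(\log^4t+t^{3/2-2\alpha}\big).
\]
Since $t^{1/2}e(t)=1+\sup_{\tau\le t}\tau^{1/2}\E(\tau)$, we conclude that
\begin{equation}\label{edecay}
e\lesssim t^{-1/2}\log^4t+t^{1-2\alpha}.
\end{equation}
Thus $\fa$ and $\int_t^\infty m$ decay like a power of $t$. By \eqref{nprime}, the functions $\bn_1,\bn_2,X_1$ converge at a power rate. Proposition \ref{anti}(i) completes the proof. \qed

\section{Pointwise estimates}

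We prove Proposition \ref{P2}. Let $\ve=\frac14(\alpha-\frac34)\in(0,\frac1{32}]$. By \eqref{edecay} and Proposition \ref{high},
\[
e\lesssim t^{-1/2+},\qquad \fa\lesssim t^{-1/4-4\ve+}.
\]
On $\zeta\le7\sigma/8$ we have $\|(V_x,K)\|_{H^1}\lesssim t^{-3/4+}$ and $|V|\lesssim t^{-1/2+}$. On $\zeta\le2\la_-$ Lemma \ref{ext} gives $|g|\lesssim t^{-\alpha}$.

\medskip
\emph{Step 1. The shock zone $\zeta\ge3\sigma/4$.} The proof of \eqref{N}, restricted to $x>\sigma t/2$, gives
\[
\int_{\sigma t/2}^\infty|V|^2dx\lesssim t^{1/2}\fa\|V_x\|+t^{-1/2}\|V\| .
\]
By \eqref{ES}, $\E_S+\av{D_S}\lesssim t^{-1/2-4\ve+}$. By \eqref{Eh} and \eqref{DS}, $\E_h\lesssim t^{-3/2+}$ and $D_S\lesssim t^{-1-2\ve+}$. So $K=O(t^{-1/2-\ve+})$ in this zone, and the same holds for $V$ on bounded sets of $y$.

Next, $(J-\sigma V)_x=-V^2+\Xi U^S_y$. Hence
\[
\|\chi_S(J-\sigma V)\|_\infty^2\lesssim(\E_S\E_h)^{1/2}+D_S+e/t\lesssim t^{-1-2\ve+}.
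\]
For $|y|$ large the matrix $\bar A-\sigma$ is invertible, and $J-\sigma V=(\bar A-\sigma+o(1))V+O(|K|)$. Thus $|V|\lesssim t^{-1/2-\ve+}$ in the whole zone.

\medskip
\emph{Step 2. Components away from their own layer.} Suppose that on an interval of length at least $\sqrt t$
\begin{equation}\label{interp}
\phi=R_x+\mathfrak p,\qquad \|R\|\lesssim t^{1/4-4\ve+},\qquad \|\phi_x\|\lesssim t^{-3/4+}.
\end{equation}
Comparing $\phi$ with a smooth average over the length $t^{1/2-2\ve}$ gives
\[
\|\phi\|_\infty\lesssim\|\mathfrak p\|_\infty+t^{-1/2-\ve+}.
\]
By Proposition \ref{anti}, the following components are therefore $O(t^{-1/2-\ve+})$ for $2\la_-\le\zeta\le3\sigma/4$:
\begin{itemize}
\item $\bl_+\cdot V$, everywhere;
\item the stationary components, for $\zeta\le\la_*/2$;
\item $\bl_-\cdot V$, outside $\frac54\la_-\le\zeta\le\frac78\la_*$.
\end{itemize}

\emph{Step 3. The contact layer.} Let $\chi(\zeta)$ be supported in $(\frac34\la_*,\frac78\sigma)$ and equal to $1$ on $[\frac12\la_*,\frac34\sigma]$. Since $\|R_0\|\lesssim t^{1/4}$, Lemma \ref{scalar} gives
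\[
\Lc_0\big(\chi(R_0-N_0)\big)=S^a+S^b+\pa_x(\chi r_0),\qquad \|S^a\|\lesssim t^{-3/4},\qquad |S^b|\lesssim\chi S_0'.
\]
On $[T/2,T]$ write $\chi(R_0-N_0)=R^a+R^b$, where $R^a$ carries the data at $T/2$ and the source $S^a$. After parabolic rescaling, the coefficients of $\Lc_0$ and their $x$-derivatives are bounded. So its propagator over a time $\tau\le T$ maps $L^2$ data to a gradient of supremum norm $O(\tau^{-3/4})$. Hence $\|R^a_x(T)\|_\infty\lesssim T^{-1/2}$. By the energy estimate and \eqref{S0}, $\|R^b(T)\|\lesssim T^{1/2}\fa$.

Apply \eqref{interp} to $\phi=\ell\cdot(V-W^m_x)$ with $R=R^b+N_0$. For each stationary $\ell$ we get $\ell\cdot V=\ell\cdot W^m_x+O(t^{-1/2})$. The vectors $\bn_1,\bn_2$ are now bounded. So \eqref{blend} and Lemma \ref{cov} give
\[
\ell^0\cdot V=\tfrac12\mathfrak m\log t\;Z_x+O(t^{-1/2}),\qquad u_2,u_3=O(t^{-1/2}).
\]
Since $\ell^0\cdot\br_0=\frac53$, this and Step 2 mean that $V=-Y\Theta_x\br_0+O(t^{-1/2})$ for $\frac12\la_*\le\zeta\le\frac34\sigma$.

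\medskip
\emph{Step 4. The fan.} Only $\bl_1\cdot V$ on $\frac54\la_-\le\zeta\le\frac78\la_*$ remains. We work on $2\la_-\le\zeta\le\frac12\la_*$. By Step 2,
\[
\bl_1\cdot(F(U)-F(\bar U))=w\,\bl_1\cdot V+\tfrac12(\bl_1\cdot V)^2+O(t^{-1-\ve+}).
\]
By \eqref{res},
\[
-\bl_1\cdot\int_{-\infty}^x\Res\,dx=d_1I_{xx}-I_t-\tfrac12I_x^2+O(t^{-3/2}).
\]
Now $|W|\lesssim t^{1/4+}$, so all the other terms in the proof of Lemma \ref{scalar} for $i=1$ are $O(t^{-5/4+})$. Therefore $\mathcal W=I+R_1-N_1-\varphi_1$ satisfies
\begin{equation}\label{HJ}
\mathcal W_t+\tfrac12\mathcal W_x^2-d_1(w)\mathcal W_{xx}=O(n(t)),
\end{equation}
where $n=t^{-1-\ve+}+t^{-1/2+}\|\varphi_{1,x}\|_\infty+\|\varphi_{1,x}\|_\infty^2$. We have $\int_{t/2}^tn\lesssim t^{-\ve+}$.

We construct a reference solution. Let $d_*=d_1(\la_*)$ and $\gamma_*=\bl_1(\la_*)\cdot\bw_1/(2d_*)$. By Lemma \ref{cov}, $|\gamma_*|<1$. With $x'=x-\la_*t$, put
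\begin{gather*}
\psi=-2d_*\log\int_0^\infty t^{-1/2}e^{-(x'-r)^2/(4d_*t)}\,r^{-\gamma_*}dr,\\
\mathcal W^*=\la_*x-\tfrac12\la_*^2t+\psi+(d_1(w)-d_*)\log t .
\end{gather*}
By the Hopf--Cole formula, the first three terms of $\mathcal W^*$ solve \eqref{HJ} with viscosity $d_*$ and right side zero. Laplace's method gives
\[
\psi=\mathrm{const}+O(t/x'^2)+
\begin{cases}2d_*\gamma_*\log x',&x'\ge\sqrt t,\\[1mm]
\dfrac{x'^2}{2t}+d_*\log t+2d_*(1-\gamma_*)\log\dfrac{|x'|}t,&x'\le-\sqrt t,\end{cases}
\]
and these expansions may be differentiated. Hence, to the right of the left edge layer, $\mathcal W^*_x=w+O(t^{-1/2})$ and $\mathcal W^*_{xx}=O(1/t)$. The residual of $\mathcal W^*$ in \eqref{HJ} is there
\[
(d_1(w)-d_*)(t^{-1}-\psi_{xx})+O(t^{-3/2}\log t)=O(t^{-3/2}\log t).
\]
Define $\mathcal W^-$ in the same way at the left edge, with $\la_-$, $d_1(\la_-)$, $x'=\la_-t-x$, and exponent $0$ in place of $\gamma_*$. In the middle third of the fan both functions have the form
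\[
\frac{x^2}{2t}+d_1(\zeta)\log t+h(\zeta)+O(1/t)
\]
with $h$ smooth, and each derivative of the remainder gains $1/t$. Every function of this form has residual $O(t^{-2+})$. So we may glue them there with a partition of unity in $\zeta$. Call the result $\mathcal W^{\rm ref}$, and put $\vartheta=\mathcal W-\mathcal W^{\rm ref}$. Then
\begin{equation}\label{theta}
\vartheta_t+\mathcal W^{\rm ref}_x\vartheta_x+\tfrac12\vartheta_x^2-d_1\vartheta_{xx}=O(n).
\end{equation}
On the ray $\zeta=2\la_-$ we have $\vartheta=O(1)$. On the ray $\zeta=\la_*/2$ we have $R_1=2d_*\gamma_*\log x'+O(1)$ by Proposition \ref{anti}, so $\vartheta=O(1)$ there too. Since $n$ is integrable, the maximum principle gives $\vartheta=O(1)$ between the rays.

Fix $(T,x_0)$ with $\frac54\la_-\le x_0/T\le\frac78\la_*$. Consider the cylinder of half-width $\sqrt T$, over $[T/2,T]$, around the curve $\dot x=\mathcal W^{\rm ref}_x$ through this point. It lies between the two rays. Let $\vartheta^0$ solve \eqref{theta} with right side zero in this cylinder, with the boundary values of $\vartheta$. By comparison, $|\vartheta-\vartheta^0|\lesssim T^{-\ve+}$.

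After rescaling to a unit cylinder, $\vartheta^0$ is a bounded solution of a uniformly parabolic equation. Its coefficients are bounded and Lipschitz in space, and it has quadratic growth in the gradient. Such solutions have interior gradient bounds \cite[Chapter V]{LSU}. So $|\vartheta^0_x(T,x)|\lesssim T^{-1/2}$ for $|x-x_0|\le\frac12\sqrt T$.

Take $L=T^{1/2-\ve/2}$. The mean of $\bl_1\cdot V$ over $[x_0,x_0+L]$ is then $O(T^{-1/2}+T^{-\ve+}/L)=O(T^{-1/2})$. Its oscillation on that interval is $O(L^{1/2}T^{-3/4+})=o(T^{-1/2})$. This completes the proof of Proposition \ref{P2}. \qed

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{logistic}}
By \eqref{prof}, the function $U^S-U^*-z[U]$ has $z$-derivative $O(\delta_S^2)$. It vanishes at $z=0$ and $z=1$, so it is $O(\delta_S^2z(1-z))$. Let
\[
\mathcal F(U)=\bl_3\cdot\big(F(U)-F(U^*)-\sigma(U-U^*)\big).
\]
Its gradient is $O(\delta_S)$ near the profile. Along the chord $U^*+z[U]$ it vanishes at both ends, and its second derivative is $-b_3\delta_S^2(1+O(\delta_S))$. Hence
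\[
\mathcal F(U^S)=\tfrac12b_3\delta_S^2z(1-z)(1+O(\delta_S)).
\]
The integrated conservation law and \eqref{prof} give $\mathcal F(U^S)=-\bl_3\cdot\Pi G^S=d_3\delta_Sz_y(1+O(\delta_S))$. The lemma follows. \qed

\subsection{Proof of Lemma \ref{cov}}
The elements of $\mathfrak L$ are the solutions of $\ell'=-(\ell\cdot\br_1')\bl_1$ that annihilate $\br_1$ at one point. So $\dim\mathfrak L=4$. Along the rarefaction curve, with $'=d/d\la$,
\[
c'=-1,\quad v'=\frac{3v}{4c},\quad u_1'=\frac{3v}4,\quad \theta'=-\frac\theta{2c},\quad \varrho'=\frac\varrho{4c},\quad \frac pc=\frac{p_*}{c_*\varrho}.
\]
The covector $(\nabla s)'=-S\br_1$ is parallel to $\bl_1$, and so $\ell^0\in\mathfrak L$. Next,
\[
\bl_+=(-c,1,0,0,0)+\frac pc\nabla s,\qquad (\nabla s)'=\frac{\nabla s}{2c}-\frac{(c,1,0,0,0)}{2p}.
\]
These give $(\varrho^2\bl_+)'=3(p_*/c_*)\varrho'\,\nabla s=-\gamma'\ell^0$. Hence $(\ell^+)'=\gamma(\ell^0)'$, and $\ell^+\in\mathfrak L$. Note that $\ell^+(\la_*)=\bl_+(U_*)$ and $\ell^0(\la_*)=(p_*,0,0,0,1)$.

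Since $\mu$ and $\kappa$ are multiples of $\sqrt\theta$,
\[
\br_1\cdot SB\br_1=\frac{4\mu\,u_1'^2}{3v\theta}+\frac{\kappa\,\theta'^2}{v\theta^2}=\frac{10\mu+3\kappa}{20p}=\frac{\Sigma}{c},\qquad \Sigma=\frac{(10\mu_*+3\kappa_*)c_*}{20p_*}.
\]
With $d\la/c=4\,d\varrho/\varrho$ and $\varrho_-=\sqrt{\theta_*/\theta_-}$, we obtain
\begin{align*}
j_{\ell^0}&=-4\theta_*\Sigma\int_{\varrho_-}^1\frac{d\varrho}\varrho=-\frac3{20}(10\mu_*+3\kappa_*)c_*v_*\log\frac{\theta_-}{\theta_*},\\
j_{\ell^+}&=-\frac{12p_*\Sigma}{c_*}\int_{\varrho_-}^1\frac{1-\varrho}\varrho\,d\varrho=-\frac35(10\mu_*+3\kappa_*)\Phi(\varrho_-).
\end{align*}
Furthermore, using $p_*-p_+=\sigma^2\delta_S$,
\[
\bl_+(U_*)\cdot[U]=-\frac{\delta_S}5\big(5\sigma+c_*(3+2p_+/p_*)\big)\ne0,\qquad \ell^0(\la_*)\cdot[U]=\sigma^2\delta_S^2 .
\]
In \eqref{lin}, the equations involving $\bl_+$ determine $\fx$, and hence $\bw_2$, for any right side. The remaining equations then determine all five components of $\bw_1$. So the system is invertible. For the given right side,
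\[
\fx=\frac{j_{\ell^+}}{\bl_+(U_*)\cdot[U]},\qquad \ell^0(\la_*)\cdot(\bw_2-\bw_1)=\sigma^2\delta_S^2\fx-j_{\ell^0}.
\]
These are the values in \eqref{const}. Finally $|j_{\ell^0}|+|j_{\ell^+}|+\delta_S\fx\le C_0\delta_R$, which bounds $\bw_1$. \qed

\begin{thebibliography}{99}
\small
\bibitem{Al} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, Invent. Math. 145 (2001), 597--618.
\bibitem{CN} R. Caflisch and B. Nicolaenko, Shock profile solutions of the Boltzmann equation, Comm. Math. Phys. 86 (1982), 161--194.
\bibitem{Chen} L. Chen, Time-decay rates toward a rarefaction-contact-shock composite wave for the one-dimensional Navier--Stokes--Fourier equations, arXiv:2611.23912.
\bibitem{CKK} M. Choe, M.-J. Kang and C. Kim, Hydrodynamic limit of the Boltzmann equation toward generic Riemann solutions with shocks, arXiv:2605.24392.
\bibitem{GPS} F. Golse, B. Perthame and C. Sulem, On a boundary layer problem for the nonlinear Boltzmann equation, Arch. Ration. Mech. Anal. 103 (1988), 81--96.
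\bibitem{Go} J. Goodman, Nonlinear asymptotic stability of viscous shock profiles for conservation laws, Arch. Ration. Mech. Anal. 95 (1986), 325--344.
\bibitem{Grad} H. Grad, Asymptotic theory of the Boltzmann equation II, in: Rarefied Gas Dynamics, Vol. 1, Academic Press, 1963, 26--59.
\bibitem{HXY} F. Huang, Z. Xin and T. Yang, Contact discontinuity with general perturbations for gas motions, Adv. Math. 219 (2008), 1246--1297.
\bibitem{KV} M.-J. Kang and A. Vasseur, Contraction property for large perturbations of shocks of the barotropic Navier--Stokes system, J. Eur. Math. Soc. 23 (2021), 585--638.
\bibitem{KVW} M.-J. Kang, A. Vasseur and Y. Wang, Time-asymptotic stability of generic Riemann solutions for compressible Navier--Stokes--Fourier equations, arXiv:2306.05604.
\bibitem{Kaw} S. Kawashima, The Boltzmann equation and thirteen moments, Japan J. Appl. Math. 7 (1990), 301--320.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, Linear and Quasilinear Equations of Parabolic Type, Amer. Math. Soc., 1968.
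\bibitem{LYY} T.-P. Liu, T. Yang and S.-H. Yu, Energy method for Boltzmann equation, Physica D 188 (2004), 178--192.
\bibitem{LYYZ} T.-P. Liu, T. Yang, S.-H. Yu and H. Zhao, Nonlinear stability of rarefaction waves for the Boltzmann equation, Arch. Ration. Mech. Anal. 181 (2006), 333--371.
\bibitem{LY04} T.-P. Liu and S.-H. Yu, Boltzmann equation: micro-macro decompositions and positivity of shock profiles, Comm. Math. Phys. 246 (2004), 133--179.
\bibitem{LY13} T.-P. Liu and S.-H. Yu, Invariant manifolds for steady Boltzmann flows and applications, Arch. Ration. Mech. Anal. 209 (2013), 869--997.
\bibitem{MZ} G. M\'etivier and K. Zumbrun, Existence and sharp localization in velocity of small-amplitude Boltzmann shocks, Kinet. Relat. Models 2 (2009), 667--705.
\bibitem{SZ} A. Szepessy and K. Zumbrun, Stability of rarefaction waves in viscous media, Arch. Ration. Mech. Anal. 133 (1996), 249--298.
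\bibitem{WY} Y. Wang and Q. Yu, Time-asymptotic stability of generic Riemann solutions for Boltzmann equation, arXiv:2501.04399.
\bibitem{Yu} S.-H. Yu, Nonlinear wave propagations over a Boltzmann shock profile, J. Amer. Math. Soc. 23 (2010), 1041--1118.
\end{thebibliography}
\end{document}
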